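\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\bv}{\mathbf v}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2.}

\begin{document}

\title{On non quantized anisotropic type II blow up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\pa_tu=\Delta u+|u|^{p-1}u$ on $\R^{d+m}$ for any $d\ge 11$, any $p$ above the Joseph--Lundgren exponent $p_{JL}(d)$, and any $m\geq1$. We construct positive solutions with smooth compactly supported data which blow up at one point and concentrate the $d$ dimensional soliton, at a scale depending on time and on the other $m$ variables. A fixed power of this scale can be prescribed in a large class of polynomials, which need not be homogeneous. As a consequence, the type II blow up exponents are dense in a half line whenever $n\geq 12$ and $p>p_{JL}(n-1)$. For the cubic equation in dimension $n\ge14$, the rate $\|u(t)\|_{L^\infty}\sim(T-t)^{-\mu}$ occurs for every rational $\mu\ge 3/2$.
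\end{abstract}

\maketitle

\section{Introduction}

\subsection{On type II blow up rates}

This paper concerns the Cauchy problem
\begin{equation}\label{NLH}
\pa_tu=\Delta u+|u|^{p-1}u,\qquad u(0)=u_0,\qquad x\in\R^n.
\end{equation}
Blow up at time $T$ is of type II if $(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty}$ is unbounded. We ask which rates are then possible. Let
\begin{equation}\label{JL}
d\ge11,\qquad p>p_{JL}(d)=1+\frac4{d-4-2\sqrt{d-1}},\qquad \beta=\frac2{p-1}.
\end{equation}
In $\R^d$ the equation has the singular steady state $\Phi=c_\infty r^{-\beta}$, where $c_\infty^{p-1}=\beta(d-2-\beta)$. Let $\gamma$ be the smaller root of $\gamma(d-2-\gamma)=pc_\infty^{p-1}$, and set
$$\alpha=\gamma-\beta>2,\qquad N=d-2\gamma>2,\qquad g=\min\{2,N-2\}.$$
The regular positive radial steady states are the solitons $Q_\la(r)=\la^{-\beta}Q(r/\la)$. We normalize $Q$ so that $Q=\Phi-r^{-\gamma}+o(r^{-\gamma})$ at infinity.

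\medskip\noindent{\em Radial blow up}. For $n=d$, Herrero and Vel\'azquez \cite{HV} found solutions which concentrate $Q$ with the rates
\begin{equation}\label{quant}
\|u(t)\|_{L^\infty}\sim (T-t)^{-\frac{2}{p-1}\frac\ell\alpha},\qquad \ell\in\mathbb N,\quad \ell>\frac\alpha2.
\end{equation}
See also \cite{Mi1,MS}, and \cite{Se} for $p=p_{JL}$. Under additional assumptions on the data, Matano \cite{Ma} and Mizoguchi \cite{Mi2} proved that radial type II rates belong to this quantized list.

\medskip\noindent{\em Non radial blow up}. Collot \cite{Co} obtained the rates \eqref{quant} without symmetry. Collot, Merle and Rapha\"el \cite{CMR} showed that the $d$ dimensional rates \eqref{quant} also occur at an isolated point of $\R^{d+1}$, provided $p\ge3$ and $N>4$. Their solutions concentrate the $d$ dimensional soliton at a scale which depends on the last variable. For special exponents, critical bubbles can concentrate along a fixed circle \cite{DMW} or along a collapsing sphere \cite{DMWZ}; the latter gives, for $p=3$ and $n\geq 5$, one further rate with a logarithmic correction. Quittner and Souplet \cite{QS} obtained arbitrarily fast growth along a sequence of times, for solutions which blow up at spatial infinity. Continua of rates exist for dispersive models, see \cite{XL} for the supercritical Schr\"odinger equation. For \eqref{NLH} with $(n,p)$ fixed, the exponents previously obtained for blow up at a finite point form, as far as we know, a discrete set.

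\subsection{Prescribing the anisotropic scale}

Let $n=d+m$, $x=(y,z)\in\R^d\times\R^m$, $r=|y|$ and $s=T-t$. A function is {\em cylindrical} if it depends on $y$ only through $r$. If we write $u=\Phi(r)-r^{-\gamma}H$ and linearize, we find
\begin{equation}\label{bessel}
\pa_tH=\Delta_*H,\qquad \Delta_*=\pa_r^2+\frac{N-1}r\pa_r+\Delta_z.
\end{equation}
Since $Q_\la\approx\Phi-\la^\alpha r^{-\gamma}$ for $r\gg\la$, matching suggests that $\la^\alpha=H|_{r=0}$. Every polynomial in $(s,z)$ is the trace of a solution to \eqref{bessel}. We prove that a large class of these traces is realized by the nonlinear flow.

\begin{theorem}[Blow up with a prescribed polynomial scale]\label{main}
Assume \eqref{JL}, and let $m\ge1$, $n=d+m$. Pick an integer $\ell>\alpha/2$ and real numbers $k\ge2$ and $q$ with
\begin{equation}\label{gap}
\ell\le q<\ell+\frac g\alpha\Big(\ell-\frac\alpha2\Big).
\end{equation}
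Let $f(s,z)=\sum c_{i,a}s^iz^a$ be a real polynomial on $\R\times\R^m$ such that, for some $c>0$,
\begin{gather}
c_{\ell,0}>0,\qquad c_{i,a}=0\ \text{ whenever }\ i+\frac{|a|}k<\ell,\label{H1}\\
f(s,z)\ge c\,(s+|z|^k)^q\ \text{ for $(s,z)$ near the origin with } s\ge0.\label{H2}
\end{gather}
Set $\la=f^{1/\alpha}$. There exist $R,C,\eta>0$ such that, for every small $T>0$, there is a nonnegative cylindrical $u_0\in C_c^\infty(\R^n)$ whose solution is positive for $t>0$, blows up at time $T$ at the origin only, and has the following properties.

\noindent{\em 1. Profile}: for $0\le t<T$,
\begin{equation}\label{profile}
\Big|\frac{u(t,x)}{Q_{\la(T-t,z)}(r)}-1\Big|\le C(T-t+|x|^2)^{\frac\eta2}\ \text{ if }|x|\le R,\qquad |u(t,x)|\le C\ \text{ if }|x|\ge R.
\end{equation}
\noindent{\em 2. Blow up speed}: as $t\to T$,
\begin{equation}\label{speed}
\|u(t)\|_{L^\infty}=(Q(0)+o(1))\Big(\min_{|z|\le R}f(T-t,z)\Big)^{-\frac\beta\alpha}.
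\end{equation}
\noindent{\em 3. Finite codimensional stability}: there is a Lipschitz map $\pi$, from a neighborhood of $0$ in the space of bounded continuous cylindrical functions into a finite dimensional subspace of $C_c^\infty(\R^n)$, such that $\pi(0)=0$ and the solution with data $u_0+\varphi+\pi(\varphi)$ also satisfies \eqref{profile} and \eqref{speed}.
\end{theorem}

\begin{corollary}[A dense set of rates]\label{rates}
Assume \eqref{JL} and $n\ge d+1$. Let $A>0$, and let $q$ be a rational number satisfying \eqref{gap} for some integer $\ell>\alpha/2$. Then \eqref{NLH} has a positive solution with data in $C_c^\infty(\R^n)$ which blows up at a single point with
$$\|u(t)\|_{L^\infty}=(A+o(1))\,(T-t)^{-\frac2{p-1}\frac q\alpha}.$$
Every rational $q\ge\lceil\frac\alpha2+\frac\alpha g\rceil$ is admissible.
\end{corollary}

\noindent{\em Comments on the result}.

\medskip\noindent{\em 1. Comparison with \cite{CMR}}. The profiles of \cite[Theorem 1.1]{CMR} correspond to $m=1$, $k=2$, $q=\ell$ and $f=cs^\ell(1+aP_{2\ell}(z/\sqrt s))$, where $P_{2\ell}$ is a Hermite polynomial and $0<a\ll1$. Already for $k=2$, Theorem \ref{main} allows any number of variables $z$ and any parabolically homogeneous polynomial of degree $2\ell$ which is positive on $\{s\ge0\}\setminus\{0\}$, with no smallness or parity condition. It also removes the assumptions $p\ge3$ and $N>4$, and yields positive solutions.

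\medskip\noindent{\em 2. Failure of quantization}. For $p=3$ and $d=13$ we have $\gamma=5$, $\alpha=4$ and $g=1$. Hence every rational $\mu\ge3/2$ is a blow up exponent of the cubic equation in every dimension $n\ge14$. The fractional rates come from
\begin{equation}\label{example}
f=(s+|z|^k)^{\ell-2}\big[(s-|z|^k)^2+|z|^{2k+j}\big],\qquad q=\ell+\frac jk,
\end{equation}
with $j,k$ positive even integers. At a given small $z\neq0$, the bubble almost blows up at time $T-|z|^k$ and then widens again. The maximum of $u(t)$ therefore lies near $|z|=(T-t)^{1/k}$, which for $k>2$ is far outside the self similar zone.

\medskip\noindent{\em 3. Shape of the bubble}. The choice $f=s^\ell+|z|^{2j}$ with $j\ge\ell$ and $k=2j/\ell$ gives the rate \eqref{quant}, with a bubble of length $(T-t)^{\ell/(2j)}$ in the $z$ directions instead of $\sqrt{T-t}$.

\medskip\noindent{\em 4. Assumption \eqref{gap}}. It ensures that the error of our first approximation is smaller than $f$, even where $f$ degenerates. We do not claim that it is sharp, and we prove nothing about irrational $q$.

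\medskip
The proof has two main ingredients.

\medskip\noindent{1. Inversion of the linearized flow}. We solve the linearized equation among functions vanishing to an arbitrarily high order at the blow up point, at the cost of finitely many parameters in the data. A barrier treats the soliton core and an explicit kernel treats the exterior. No modulation equation is needed.

\medskip\noindent{2. Correction near $z=0$}. With $\rho^2=s+|x|^2$, the polynomial $f$ may be as small as $\rho^{kq}$, while the error of the first approximation vanishes only to an order close to $2\ell$ on $\{z=0\}$. Dense sets of rates require $k$ unbounded. We bridge this gap by cancelling exactly a long Taylor polynomial in $z$ of the error. This is a system of $d$ dimensional equations, triangular up to terms which are small when $k>2$.

\medskip
Several ideas come from earlier work. The matching of $Q_\la$ with solutions of \eqref{bessel} is due to \cite{HV}, and its $z$ dependent form to \cite{CMR}. Sz\'ekelyhidi \cite{Sz} constructed minimal hypersurfaces by gluing Hardt--Simon leaves along a homogeneous Jacobi field of a cylindrical cone; our doubly weighted norms and the barrier of Lemma \ref{theta} are modelled on that elliptic theory. The interior and exterior splitting is in the spirit of \cite{DMW}. Subtracting Taylor polynomials from a heat potential is classical, see \cite{Han}. Treating the Taylor coefficients on an axis separately recalls \cite{CGM}.

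\subsection*{Notations}
We use the following known facts \cite{Li,GNW}, also recalled in \cite[Section 1]{CMR}. The function $Q$ is decreasing, $0<Q<\Phi$, $\Lambda Q:=\beta Q+rQ'>0$, and for all $\delta<g$ and $j\in\mathbb N$,
\begin{equation}\label{Qasy}
\Gamma:=Q-\Phi+r^{-\gamma}\quad\text{satisfies}\quad|(r\pa_r)^j\Gamma|\lesssim r^{-\gamma-\delta}\ \text{ for }r\ge1.
\end{equation}
We put $\Gamma_\la=\la^{-\beta}\Gamma(r/\la)=Q_\la-\Phi+\la^\alpha r^{-\gamma}$ and $\cE(u)=\pa_tu-\Delta u-|u|^{p-1}u$. For cylindrical $w$ and $r>0$,
\begin{equation}\label{conj}
(\pa_t-\Delta-p\Phi^{p-1})(r^{-\gamma}w)=r^{-\gamma}(\pa_t-\Delta_*)w.
\end{equation}
Let $\kappa=2\ell/\alpha-1>0$, so that \eqref{gap} reads $2\ell\le 2q<2\ell+g\kappa$. We fix, in this order:
\begin{itemize}
\item $0<\delta<g$ such that $K_0:=2\ell+\delta\kappa>2q$;
\item $K\in(2q,K_0)$ such that none of the numbers $K':=kK/2$ and $K-2j/k$, $j\in\mathbb N$, is an integer;
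\item $0<\ep<\min\{1,N-2\}$ such that $K>2q(1+\ep/\alpha)$.
\end{itemize}
We use the distances
$$\rho=(s+|x|^2)^{\frac12},\qquad\sigma=(s+r^2+|z|^k)^{\frac12},\qquad\sigma_*=\max\{s,|z|^k\}^{\frac12}$$
on the set $\cB=\{0<s\le R_0^2,\ |x|\le R_0\}$, where $\rho^{k/2}\lesssim\sigma\le\rho$. The radius $R_0<1$ is chosen in Lemma \ref{scale}, decreased in Lemma \ref{ansatz}, and then fixed. Implicit constants never depend on $T$, and $A\sim B$ means $A\lesssim B\lesssim A$. We write $o_T(1)$ for a constant which tends to $0$ with $T$. The exponent $\eta>0$ may be decreased finitely many times. The smooth function $0\le\chi\le1$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and $\theta=1-\chi$.

All functions are cylindrical. Solutions are strong solutions: they are continuous up to $t=0$, and locally in the parabolic Sobolev space $W^{2,1}$ with any finite exponent.

\section{Inversion of the linearized flow}

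\subsection{Setting of the problem}
On $\cB$ we set $L=r+\la$ and $\Omega=\sigma_*^{2\ell-2}\la^{-\alpha}$. Note that $Q_\la\sim L^{-\beta}$.

\begin{lemma}[Slow variation of the scale]\label{scale}
For $R_0$ small, we have on $\cB$:
\begin{gather}
\sigma_*^{2q/\alpha}\lesssim\la\lesssim\sigma_*^{1+\kappa},\qquad3\la<\sigma_*,\qquad\sigma^{2q/\alpha}\lesssim L\lesssim\sigma,\label{size}\\
\sigma^{2\ell-2}L^{2-\alpha}+\sigma^KL^{-\alpha-\ep}\lesssim\sigma^\eta,\label{gain}\\
|\pa_t\log\la|+|\nabla_z\log\la|^2+|\nabla_z^2\log\la|\lesssim\Omega,\qquad\la^2\Omega\lesssim\sigma_*^\eta.\label{slow}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{H1},
\begin{equation}\label{fder}
|\pa_s^i\pa_z^af|\lesssim\sigma_*^{2\ell-2i-2|a|/k}.
\end{equation}
Together with \eqref{H2} and $2q/\alpha>1$, this gives \eqref{size}. The lower bound on $L$ then gives \eqref{gain}, because $K>2q(1+\ep/\alpha)$ and
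$$2\ell-2+(2-\alpha)\frac{2q}\alpha\ge2\ell-2q+2\kappa>0.$$
Taking $r=0$ in \eqref{gain} yields $\la^2\Omega\lesssim\sigma_*^\eta$.

Since $k\ge2$, \eqref{fder} gives $|\pa_tf|+|\nabla^2_zf|\lesssim\sigma_*^{2\ell-2}$. For the gradient we use Glaeser's argument. Let $M_0=C\sigma_*^{2\ell-4/k}$ with $C$ large. As $f\ge0$, Taylor's formula gives $0\le f-h|\nabla_zf|+M_0h^2$ for $0\le h\le\sigma_*^{2/k}$. The value $h=\sqrt{f/M_0}$ is allowed, so $|\nabla_zf|^2\le4M_0f\lesssim\sigma_*^{2\ell-2}f$. This proves \eqref{slow}.
\end{proof}

For $\nu>0$ and $|x|\le R_0$, let
$$V=pQ_\la^{p-1},\qquad W_\nu=\rho^{\nu+\ep}L^{-\gamma-\ep}.$$
For $|x|>R_0$ we set $V=0$ and $L=W_\nu=1$. Let $\cL=\pa_t-\Delta-V$. On $[0,T)\times\R^n$ we use the norms
$$\|v\|_{X_\nu}=\sup\frac{|v|}{W_\nu},\qquad\|h\|_{Y_\nu}=\sup\frac{|h|}{W_\nu(L^{-2}+T^{-1})},\qquad\|\varphi\|_\nu=\sup_{\R^n}\frac{|\varphi|}{W_\nu|_{t=0}},$$
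for $v,\varphi$ continuous and $h$ measurable. For each $\rho_1>0$, $L$ is bounded below on $\{\rho\ge\rho_1\}$. Hence, for any $\eta>0$,
\begin{equation}\label{small}
\min\{\rho,1\}^\eta L^{-2}\le o_T(1)\,(L^{-2}+T^{-1}).
\end{equation}

All these objects have a {\em radial version}, marked with a superscript $0$, in which $m=0$ and $\la$ is replaced by $\la(s,0)$. Lemma \ref{scale} holds for it by restriction to $z=0$, and the rest of this section applies to both versions.

\begin{proposition}[Right inverse]\label{lin}
Let $\nu>0$ not be an integer, and let $T$ be small. There are a finite dimensional space $\cF$ of smooth functions supported in $\{|x|\le2T^{1/4}\}$ and a linear map $(h,\varphi)\mapsto v=\mathcal R_\nu(h,\varphi)$ such that $\cL v=h$, $v(0)-\varphi\in\cF$, and
\begin{gather}
\|v\|_{X_\nu}\lesssim\|h\|_{Y_\nu}+\|\varphi\|_\nu,\label{lin1}\\
|\nabla v|\lesssim\|h\|_{Y_\nu}W_\nu\,(L^{-1}+T^{-1/2})\quad\text{if }\varphi=0.\label{lin2}
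\end{gather}
\end{proposition}

\subsection{Interior problem}

\begin{lemma}[Damped flow]\label{int}
There is $C_1>0$, independent of $T$, such that the following holds with $M=C_1\rho^{-2}\mathbf 1_{\rho\le\sqrt T}$. The solution to $(\cL+M)v=h$, $v(0)=\varphi$, satisfies \eqref{lin1} and \eqref{lin2}.
\end{lemma}

\begin{proof}
For $T'<T$, the coefficients and the data are bounded on $[0,T']\times\R^n$. So there is a unique bounded solution there, and the comparison principle applies.

\step1{The barrier} Let $\Theta$ be given by Lemma \ref{theta}, and let $\Theta_\la=\la^{-\gamma-\ep}\Theta(r/\la)\sim L^{-\gamma-\ep}$. This function does not depend on $\la$ for $r\ge R_1\la$. Hence Lemma \ref{theta} and \eqref{slow} give, on $\cB$,
$$(-\Delta_y-V)\Theta_\la\gtrsim L^{-2}\Theta_\la,\qquad|\nabla\Theta_\la|\lesssim L^{-1}\Theta_\la,\qquad|(\pa_t-\Delta_z)\Theta_\la|\lesssim\rho^\eta L^{-2}\Theta_\la.$$
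Let
$$Z=\chi(2|x|/R_0)\,\rho^{\nu+\ep}\Theta_\la+\theta(2|x|/R_0),$$
so that $Z\sim W_\nu$. For $|x|\le R_0/2$,
$$\cL Z\ge\big(cL^{-2}-C\rho^\eta L^{-2}-C\rho^{-1}L^{-1}-C\rho^{-2}\big)Z.$$
For $|x|\ge R_0/2$ we have $|\cL Z|\lesssim Z$ and $L\sim1$. We apply Young's inequality to the third term. The second term is absorbed by the first for small $\rho$, and is bounded otherwise. We obtain, with $c'>0$ and $C_1$ large,
$$\cL Z\ge\big(c'L^{-2}-C_1\min\{\rho,1\}^{-2}\big)Z.$$
Therefore $\tilde Z=e^{(C_1+1)t/T}Z\sim W_\nu$ satisfies $(\cL+M)\tilde Z\ge(c'L^{-2}+T^{-1})\tilde Z$. Comparison gives \eqref{lin1}.

\step2{The gradient} Let $\varphi=0$, and extend $v$ and $h$ by zero to $t<0$. Since $V+M\lesssim L^{-2}$,
$$|(\pa_t-\Delta)v|\lesssim\|h\|_{Y_\nu}W_\nu(L^{-2}+T^{-1}).$$
By \eqref{slow}, $\la$ is Lipschitz in $z$ and $\la^2$ is Lipschitz in $t$. So $L$ and $W_\nu$ vary by bounded factors on backward parabolic cylinders of radius $c\min\{L,\sqrt T\}$, for $c$ small. The interior gradient estimate for the heat equation on these cylinders gives \eqref{lin2}.
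\end{proof}

\subsection{Exterior problem}

\begin{lemma}[High order vanishing]\label{ext}
Let $\nu>0$ not be an integer, and let
$$|G|\le\rho^{\nu-2}(\rho/r)^\ep\,\mathbf 1_{\rho\le\sqrt T}.$$
There is $w$, depending linearly on $G$, such that $(\pa_t-\Delta_*)w=G$ for $r>0$ and
$$|w|+\rho|\nabla w|\lesssim\rho^\nu.$$
Moreover $w|_{t=0}$ is an even polynomial in $r$ and a polynomial in $z$, of total degree less than $\nu$.
\end{lemma}

\begin{proof}
\step1{The kernel} Writing the classical Bessel heat kernel with Poisson's integral for $I_{N/2-1}$, we have
$$e^{\tau\Delta_*}\phi(r,z)=\frac{c_{N,m}}{\tau^{\frac{N+m}2}}\int e^{-\frac{(r-y_1')^2+(y_2')^2+|z-z'|^2}{4\tau}}\phi(|y'|,z')\,(y_2')^{N-2}\,dy'dz'.$$
The integral is over $y'\in\R\times\R_+$ and $z'\in\R^m$, and it is even in $r$. If $|\phi|\le r^{-\ep}$, then $|\phi(|y'|,z')|\le(y_2')^{-\ep}$, and so
\begin{equation}\label{ker}
|e^{\tau\Delta_*}\phi|\lesssim\tau^{-\frac\ep2},\qquad|\nabla e^{\tau\Delta_*}\phi|\lesssim\tau^{-\frac{1+\ep}2}.
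\end{equation}

\step2{One dyadic piece} For $j\ge0$, let $\rho_j=2^{-j}\sqrt T$, $G_j=G\mathbf 1_{\rho_j/2<\rho\le\rho_j}$ and
$$w_j(t)=\int_0^te^{(t-t')\Delta_*}G_j(t')\,dt'.$$
We rescale $(s,r,z)$ parabolically so that $\rho_j=1$, and divide $w_j$ by $\rho_j^\nu$. Then $|G_j|\lesssim r^{-\ep}\mathbf 1_{\rho\le1}$. By \eqref{ker}, $\ep<1$, and the Gaussian decay away from the support,
$$|w_j|+|\nabla w_j|\lesssim(1+\rho)^{-1}.$$
If $\rho(s,r,z)\le1/4$, and $(s',|y'|,z')$ lies in the support of $G_j$ with $s'>s$, then
$$s'-s+(r-y_1')^2+(y_2')^2+|z-z'|^2\ge1/16.$$
Hence $w_j$ is smooth on $\{\rho\le1/4\}$, up to $s=0$ and across $r=0$, with all derivatives bounded uniformly in $j$. It is even in $r$ and solves \eqref{bessel} there.

Let $p_j$ be its Taylor polynomial at $(s,r,z)=0$ of parabolic degree $\lfloor\nu\rfloor$. Since $\pa_t-\Delta_*$ is parabolically homogeneous, $p_j$ solves \eqref{bessel}. We use Taylor's formula for $\rho\le1/4$ and the bounds above for $\rho\geq1/4$. In the original variables this gives
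$$|w_j-p_j|+\rho|\nabla(w_j-p_j)|\lesssim\rho_j^\nu\min\big\{(\rho/\rho_j)^{\lfloor\nu\rfloor+1},(\rho/\rho_j)^{\lfloor\nu\rfloor}\big\}.$$

\step3{Summation} As $\lfloor\nu\rfloor<\nu<\lfloor\nu\rfloor+1$, the sum of these bounds over $j$ is $O(\rho^\nu)$. So $w=\sum_j(w_j-p_j)$ converges locally uniformly with its gradient, and solves the equation. At $t=0$ it equals $-\sum_jp_j$, which is a polynomial of the stated form.
\end{proof}

\subsection{Matching}

\begin{proof}[Proof of Proposition \ref{lin}]
Normalize $\|h\|_{Y_\nu}+\|\varphi\|_\nu=1$, and let $v_1$ be given by Lemma \ref{int}. Up to a constant factor, $G=r^\gamma Mv_1$ satisfies the assumption of Lemma \ref{ext}. Let $w$ be the corresponding solution, and set
$$v_2=\chi_T\theta_\la\,r^{-\gamma}w,\qquad\chi_T=\chi(|x|/T^{1/4}),\qquad\theta_\la=\theta(r/\la).$$
Then $v_2$ satisfies \eqref{lin1} and \eqref{lin2}. Its initial value lies in the space $\cF$ of products of $\chi_T\theta_\la r^{-\gamma}|_{t=0}$ with the polynomials of Lemma \ref{ext}.

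Since $\chi_T=1$ on the support of $M$, \eqref{conj} gives $\cL(v_1+v_2)=h+\mathcal K(h,\varphi)$, where
$$\mathcal K(h,\varphi)=-(1-\theta_\la)Mv_1+\chi_T\theta_\la(p\Phi^{p-1}-V)r^{-\gamma}w+[\pa_t-\Delta,\chi_T\theta_\la](r^{-\gamma}w).$$
We estimate these terms.
\begin{itemize}
\item The first is supported in $r\le2\la$, and is $O((\la/\rho)^2L^{-2}W_\nu)$.
\item For $r\ge\la$ we have $|p\Phi^{p-1}-V|\lesssim r^{-2}(\la/r)^\alpha$. So the second is $O((\la/\rho)^\ep L^{-2}W_\nu)$.
\item By \eqref{slow}, the terms with derivatives of $\theta_\la$ are $O(\la^{-\gamma-2}\rho^\nu)$. They are supported in $r\sim\la$, so they are also $O((\la/\rho)^\ep L^{-2}W_\nu)$.
\item The terms with derivatives of $\chi_T$ are $O((T^{-1/2}+T^{-1/4}L^{-1})W_\nu)$, hence $O(T^{1/4}(L^{-2}+T^{-1})W_\nu)$.
\end{itemize}
Since $\la/\rho\lesssim\rho^\kappa$, \eqref{small} shows that $\|\mathcal K(h,\varphi)\|_{Y_\nu}=o_T(1)$. For $T$ small we solve $h'+\mathcal K(h',\varphi)=h$ by a Neumann series. We then define $\mathcal R_\nu(h,\varphi)$ as the function $v_1+v_2$ built from $(h',\varphi)$.
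\end{proof}

\section{The approximate solution}

\subsection{The reconnection}
Let $(N/2)_j$ denote the rising factorial, and define the polynomial
$$H=\sum_{j\ge0}\frac{r^{2j}}{4^jj!\,(N/2)_j}(\pa_t-\Delta_z)^jf=f+r^2H_1.$$
It solves \eqref{bessel}. Give $s,r,z$ the weights $2,1,2/k$. Since $k\ge2$, the operator $\pa_t-\Delta_z$ lowers weights by at most $2$. By \eqref{H1}, the monomials of $H$ therefore have weight at least $2\ell$, and those of $H_1$ have weight at least $2\ell-2$.

Let
$$\xi=1-\theta(r^2/s)\,\theta(r^2/|z|^k).$$
This function extends smoothly to $\{s\ge0\}\setminus\{0\}$ and is homogeneous of degree $0$ for these weights. It equals $1$ for $r\le\sigma_*$ and $0$ for $r\ge\sqrt2\sigma_*$. On $\cB$ we define
\begin{equation}\label{ubar}
\bar u=Q_\la-\theta(r/\la)\,r^{2-\gamma}H_1-(1-\xi)\Gamma_\la,\qquad E=\cE(\bar u).
\end{equation}
Since $\la^\alpha=f$,
\begin{equation}\label{outer}
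\bar u=\Phi-r^{-\gamma}H+\xi\Gamma_\la\qquad\text{for }r\ge2\la.
\end{equation}
The function $\bar u$ is smooth up to $s=0$ away from $x=0$.

\subsection{A calculus for $z$ derivatives}
We will need high order $z$ derivatives of $E$, but only in the region
$$\cG=\cB\cap\{|z|^k\le c_0(s+r^2)\},$$
where $c_0<1/5$ is small. We write $A=O_*(\omega)$ on a subset of $\cB$ if $|A|\lesssim\omega$ on that subset and, at those of its points which lie in $\cG$,
$$|\pa_z^aA|\lesssim_a\sigma^{-2|a|/k}\omega\qquad\text{for all }a.$$
The Leibniz and chain rules give three properties.
\begin{itemize}
\item These bounds can be multiplied.
\item If $A=O_*(\omega)$ and $A\gtrsim\omega$, then $A^\mu=O_*(\omega^\mu)$ for all real $\mu$.
\item A smooth function of $O_*(1)$ quantities is $O_*(1)$, provided they range in a compact subset of its domain.
\end{itemize}
We have $H=O_*(\sigma^{2\ell})$, $H_1=O_*(\sigma^{2\ell-2})$ and $\xi=O_*(1)$. For these three functions, each space derivative costs at most $\sigma^{-1}$ and each time derivative at most $\sigma^{-2}$.

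Let $\cU=\cB\cap\{r\le2\sigma_*\}$. On $\cU$ we have $\sigma\sim\sigma_*$ and $\Omega\gtrsim\sigma^{-2}$. On $\cU\cap\cG$ we have $|z|^k\le5c_0s$. Hence \eqref{H1} gives $f\sim s^\ell\sim\sigma^{2\ell}$ there, once $c_0$ and $R_0$ are small. By \eqref{fder}, on $\cU\cap\cG$,
$$|\pa_t^i\pa_z^a\log\la|\lesssim\sigma^{-2i-2|a|/k}\qquad\text{for }i+|a|\ge1.$$
Combining this with \eqref{slow}, we obtain the following rule. If $A=A(r,\la)$ satisfies $|(\la\pa_\la)^jA|\lesssim_j\omega$ for all $j\geq0$, then on $\cU$
\begin{equation}\label{rule}
A=O_*(\omega),\qquad\nabla_zA=O_*(\Omega^{1/2}\omega),\qquad(\pa_t-\Delta_z)A=O_*(\Omega\omega).
\end{equation}
By \eqref{Qasy}, this applies to $Q_\la$ with $\omega=L^{-\beta}$. For $r\ge\la$, it applies to $Q_\la-\Phi$ with $\omega=\la^\alpha r^{-\gamma}$, and to $\Gamma_\la$ and $r\pa_r\Gamma_\la$ with $\omega=\la^{\alpha+\delta}r^{-\gamma-\delta}$.

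Finally, $\la\sim\la(s,0)$ on $\cU\cap\cG$, and $L\sim r\sim L^0$ off $\cU$. Thus
\begin{equation}\label{compare}
\sigma\sim\rho^0=(s+r^2)^{1/2},\qquad L\sim L^0\qquad\text{on }\cG.
\end{equation}

\subsection{Estimate of the error}

\begin{lemma}\label{ansatz}
For $R_0$ small, we have on $\cB$:
\begin{gather}
|\bar u/Q_\la-1|\le\min\{1/4,C\sigma^\eta\},\qquad\bar u=O_*(L^{-\beta}),\label{close}\\
E=O_*(\sigma^{K_0}L^{-\gamma-2}).\label{error}
\end{gather}
\end{lemma}

\begin{proof}
Where $\xi\ne1$ we have $r\sim\sigma$ and $|\Gamma_\la|\lesssim r^{-\gamma}\sigma^{2\ell}$. So \eqref{ubar} and \eqref{gain} give
$$|\bar u-Q_\la|\lesssim\sigma^{2\ell-2}L^{2-\gamma}\lesssim\sigma^\eta L^{-\beta}.$$
Decreasing $R_0$ yields the first bound in \eqref{close}. The second follows from \eqref{ubar} and \eqref{rule} on $\cU$, and from \eqref{outer} off $\cU$. We turn to \eqref{error}.

\step1{The core $r\le3\la$} Here $\xi\equiv1$ and $\bar u=Q_\la+\phi$, where
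$$\phi=-\theta(r/\la)r^{2-\gamma}H_1=O_*(\la^{2-\gamma}\sigma^{2\ell-2}).$$
We compute
$$E=(\pa_t-\Delta_z)Q_\la+(\pa_t-\Delta)\phi-p\phi\int_0^1(Q_\la+\tau\phi)^{p-1}d\tau.$$
By \eqref{rule}, the first term is $O_*(\Omega\la^{-\beta})=O_*(\la^{-\gamma}\sigma^{2\ell-2})$. Since $\Omega\lesssim\la^{-2}$, the other two obey the same bound. This is \eqref{error}, because $\la^2\sigma^{2\ell-2}\lesssim\sigma^{2\ell+2\kappa}$.

\step2{Linear terms for $r>2\la$} Let
$$F(X)=(c_\infty+X)^p-c_\infty^p-pc_\infty^{p-1}X,\qquad X=r^\beta(Q_\la-\Phi),\qquad X'=r^\beta(\bar u-\Phi).$$
The equation of $Q_\la$ reads $(\Delta_y+p\Phi^{p-1})\Gamma_\la=-r^{-\beta-2}F(X)$. Hence \eqref{outer} and \eqref{conj} give
\begin{equation}\label{Eout}
E=\xi(\pa_t-\Delta_z)\Gamma_\la+[\pa_t-\Delta,\xi]\Gamma_\la+r^{-\beta-2}\big(\xi F(X)-F(X')\big).
\end{equation}
The first two terms are supported in $\cU$, and the second in $r\sim\sigma$. By \eqref{rule} and $\sigma^{-2}\lesssim\Omega$, both are
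$$O_*(\Omega\la^{\alpha+\delta}r^{-\gamma-\delta})=O_*(r^{-\gamma-2}\,\sigma^{2\ell-2}r^{2-\delta}\la^\delta)=O_*(r^{-\gamma-2}\sigma^{2\ell+\delta\kappa}).$$
The last step uses $\delta<2$, $r\le\sigma$ and \eqref{size}.

\step3{Nonlinear terms for $r>2\la$} By \eqref{close}, $X$ and $X'$ range in a compact subset of $(-c_\infty,\infty)$. There $F$ is smooth, and $F(0)=F'(0)=0$.

Suppose first that $r\ge\sigma_*$, so that $r\sim\sigma$. Then $X'=O_*(\sigma^{2\ell-\alpha})$, and $X=O_*(\sigma^{2\ell-\alpha})$ on $\cU$. The last term of \eqref{Eout} is thus $O_*(r^{-\gamma-2}\sigma^{4\ell-\alpha})$, and $4\ell-\alpha=2\ell+\alpha\kappa\ge K_0$.

Suppose now that $r<\sigma_*$, so that $\xi\equiv1$. Then
$$X=O_*(\la^\alpha r^{-\alpha}),\qquad X-X'=r^{2-\alpha}H_1=O_*(\sigma^{2\ell-2}r^{2-\alpha}),$$
and both are $O_*(1)$ by \eqref{gain}. We write $F(X)-F(X')=(X-X')(XA_1+X'A_2)$, with $A_1,A_2$ smooth functions of $(X,X')$. The last term of \eqref{Eout} is then
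$$O_*\Big(r^{-\gamma-2}\big[\sigma^{2\ell-2}\la^\alpha r^{2-\alpha}+\sigma^{4\ell-4}r^{4-\alpha}\big]\Big).$$
The first term in the bracket is at most $\sigma^{2\ell-2}\la^2\lesssim\sigma^{2\ell+2\kappa}$. The second is monotone in $r$, and $\sigma^{2q/\alpha}\lesssim r\le\sigma$. At the two endpoints it is a power of $\sigma$, with exponents $4\ell-\alpha\ge K_0$ and
$$4\ell-4+\frac{8q}\alpha-2q\ge2\ell+4\kappa-(2q-2\ell)\ge2\ell+2\kappa\ge K_0.$$
This proves \eqref{error}.
\end{proof}

\section{Correction near $z=0$}

We now raise the parabolic order of vanishing of the error to $K'=kK/2$.

\begin{proposition}\label{corr}
For $T$ small, there is a function $u_1$ on $[0,T)\times\{|x|\le R_0\}$, smooth at $t=0$, such that
\begin{gather}
|u_1/Q_\la-1|\le\min\{1/3,C\sigma^\eta\},\qquad|\nabla u_1|\lesssim T^{-1/2}\ \text{ for }|x|\ge R_0/4,\label{c1}\\
|\cE(u_1)|\le o_T(1)\,W_{K'}(L^{-2}+T^{-1}).\label{c2}
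\end{gather}
\end{proposition}

\begin{proof}
Let $\omega=\sigma^{K+\ep}L^{-\gamma-\ep}$. By \eqref{error}, $L\lesssim\sigma$ and \eqref{gain},
\begin{equation}\label{om}
E=O_*(\sigma^\eta\omega L^{-2}),\qquad\omega\lesssim\sigma^\eta L^{-\beta}.
\end{equation}
If $k=2$, then $\omega=W_{K'}$, and $u_1=\bar u$ works by \eqref{small}. We now assume $k>2$ and take $\eta\le2-4/k$.

\step1{The system for the Taylor coefficients} Let $\mathcal I=\{a\in\mathbb N^m:|a|<K'\}$. For $a\in\mathcal I$, the number $K_a=K-2|a|/k$ is positive and is not an integer. For a family $\bv=(v_a)_{a\in\mathcal I}$ of functions $v_a(t,y)\in X^0_{K_a}$, set
$$P=\sum_{a\in\mathcal I}z^av_a,\qquad|\bv|=\max_a\|v_a\|_{X^0_{K_a}}.$$
By \eqref{compare}, $P=O_*(|\bv|\omega)$ on $\cG$. By \eqref{om}, we can fix $\mu>0$ such that $|\bv|\le\mu$ implies $|P|\le Q_\la/12$ on $\cG$. For such $\bv$ we have, on $\cG$,
\begin{equation}\label{defS}
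\cE(\bar u+P)=\cL^0P-S(\bv),\qquad S(\bv)=-E+\Delta_zP+(\bar u+P)^p-\bar u^p-V^0P.
\end{equation}
The function $S(\bv)$ is smooth in $z$. Writing $[A]_a=\pa_z^aA|_{z=0}/a!$, we look for a solution of
\begin{equation}\label{system}
v_a=\mathcal R^0_{K_a}\big(\mathbf 1_{r\le R_0}[S(\bv)]_a,\,0\big),\qquad a\in\mathcal I.
\end{equation}

\step2{Contraction} Let $|\bv|,|\bv'|\le\mu$, and let a dot denote the difference between the two families. Then
$$S(\bv)-S(\bv')=(p\bar u^{p-1}-V^0)\dot P+\Delta_z\dot P+p\dot P\int_0^1\big[(\bar u+P'+\tau\dot P)^{p-1}-\bar u^{p-1}\big]d\tau.$$
The last two terms are $O_*(|\dot\bv|\,\sigma^\eta\omega L^{-2})$ on $\cG$. For the first of them, this follows from $\sigma^{-4/k}\lesssim\sigma^{2-4/k}L^{-2}$, which is where $k>2$ is used. For the second, it follows from $P'/\bar u,\ \dot P/\bar u=O_*(\sigma^\eta)$.

By \eqref{close}, $p\bar u^{p-1}-V^0=O_*(L^{-2})$ on $\cG$, and its value at $z=0$ is $O(\sigma^\eta L^{-2})$. Taking Taylor coefficients, we find for $r\le R_0$
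$$\big|[S(\bv)-S(\bv')]_a\big|\lesssim W^0_{K_a}(L^0)^{-2}\Big((\rho^0)^\eta|\dot\bv|+\sum_{|b|<|a|}\|\dot v_b\|_{X^0_{K_b}}\Big).$$
Moreover, $|[S(0)]_a|\lesssim(\rho^0)^\eta W^0_{K_a}(L^0)^{-2}$ by \eqref{om}.

Let $J=\lceil K'\rceil$. For $0<\vartheta<1$, consider the norm $\|\bv\|=\max_a\vartheta^{|a|}\|v_a\|_{X^0_{K_a}}$. On the ball $\|\bv\|\le\mu\vartheta^J$ we have $|\bv|\le\mu$. By Proposition \ref{lin} and \eqref{small}, the right hand side of \eqref{system} has Lipschitz constant at most $C(\vartheta+o_T(1)\vartheta^{-J})$ on this ball, with $C$ independent of $\vartheta$ and $T$. Its norm at $\bv=0$ is $o_T(1)$. Choosing first $\vartheta$ and then $T$ small, we obtain a fixed point with $|\bv|=o_T(1)$.

The functions $v_a(0)$ are smooth. The sources in \eqref{system} have norm $o_T(1)$ in $Y^0_{K_a}$, so \eqref{lin2} applies to each $v_a$. Hence, on $\cG$,
\begin{gather}
|P|\le o_T(1)\,\omega,\qquad|\nabla P|\le o_T(1)\,\omega\,(L^{-1}+T^{-1/2}),\label{Pb}\\
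S(\bv)=O_*\big((\sigma^\eta+o_T(1))\,\omega L^{-2}\big),\qquad\cL^0P=\sum_{a\in\mathcal I}z^a[S(\bv)]_a.\label{Sb}
\end{gather}

\step3{The corrected error} Let
$$u_1=\bar u+\psi P,\qquad\psi=\chi\Big(\frac{2|z|^k}{c_0(s+r^2)}\Big).$$
Within $\cB$, the function $\psi$ is supported in $\cG$, and $|\pa_t\psi|+|\nabla\psi|^2+|\nabla^2\psi|\lesssim\sigma^{-2}$. The bounds \eqref{c1} follow from \eqref{close}, \eqref{om} and \eqref{Pb}.

Suppose that $2|z|^k<c_0(s+r^2)$, so that $\psi\equiv1$. By \eqref{defS} and \eqref{Sb}, $-\cE(u_1)$ is the remainder of order $J$ in the Taylor expansion of $S(\bv)$ in $z$. The segment from $(t,y,0)$ to $(t,y,z)$ lies in $\cG$, and \eqref{compare} holds along it. Since $|z|\le\sigma^{2/k}$, $J\ge K'$ and $\sigma\le\rho$,
$$\big(|z|\sigma^{-2/k}\big)^J\omega\le|z|^{K'}\sigma^\ep L^{-\gamma-\ep}\le W_{K'}.$$
Thus $|\cE(u_1)|\lesssim(\sigma^\eta+o_T(1))W_{K'}L^{-2}$.

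Suppose now that $2|z|^k\ge c_0(s+r^2)$. Then $\sigma^K\lesssim|z|^{K'}$, so $\omega\lesssim W_{K'}$. We write
$$\cE(u_1)=E+\psi\,(\cL^0P+V^0P-\Delta_zP)+[\pa_t-\Delta,\psi]P-\big(u_1^p-\bar u^p\big).$$
By \eqref{om}, \eqref{Pb} and \eqref{Sb}, each term is bounded by
$$C\sigma^\eta\omega L^{-2}+o_T(1)\,\omega\,(L^{-2}+T^{-1}).$$
In both regions, \eqref{c2} now follows from \eqref{small}.
\end{proof}

\section{Closing the argument}

\subsection{Proof of Theorem \ref{main}}

\step1{Localization} Let $R=R_0/4$ and $u_2=\chi(|x|/R)u_1\ge0$, extended by zero to $\R^n$. On $\{R\le|x|\le2R\}$ we have $L\sim W_{K'}\sim1$. By \eqref{c1}, the cut off produces an additional error $O(T^{-1/2})$ there. Hence \eqref{c2} gives $\|\cE(u_2)\|_{Y_{K'}}=o_T(1)$.

\step2{Fixed point} The function $u=u_2+v$ solves the equation if and only if
$$\cL v=-\cE(u_2)+\mathcal N(v),\qquad\mathcal N(v)=|u_2+v|^{p-1}(u_2+v)-u_2^p-Vv.$$
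On $\cB$ we have $\rho^{K'}\lesssim\sigma^K$. So \eqref{gain} gives
\begin{equation}\label{Wsmall}
W_{K'}\lesssim\sigma^KL^{-\gamma-\ep}\lesssim\sigma^\eta Q_\la.
\end{equation}
Fix $\mu'>0$ such that $\mu'W_{K'}\le Q_\la/6$ on $\cB$, and let $|v|\le\mu'W_{K'}$. For $|x|\le R$ we then have
\begin{equation}\label{final}
|(u_2+v)/Q_\la-1|\le\min\{1/2,C\sigma^\eta\}.
\end{equation}
For $|x|\ge R$, the functions $u_2$, $v$ and $V$ are bounded, and $L\sim1$. Therefore, everywhere,
$$\big|p|u_2+v|^{p-1}-V\big|\lesssim\min\{\rho,1\}^\eta L^{-2}.$$
By \eqref{small}, $\mathcal N$ maps the ball of radius $\mu'$ in $X_{K'}$ into $Y_{K'}$ with Lipschitz constant $o_T(1)$, and $\mathcal N(0)=0$. For $T$ and $\|\varphi\|_{K'}$ small, the map
$$v\mapsto\mathcal R_{K'}\big(-\cE(u_2)+\mathcal N(v),\varphi\big)$$
is thus a contraction of this ball. Its fixed point $v^\varphi$ is Lipschitz in $\varphi$, and $v^\varphi(0)-\varphi\in\cF$.

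The function $u^\varphi=u_2+v^\varphi$ is a strong solution, bounded on $[0,T']\times\R^n$ for each $T'<T$. It is therefore the classical solution of \eqref{NLH} with data $u^\varphi(0)$. By \eqref{final} and the bounds for $|x|\ge R$, it satisfies \eqref{profile}.

\step3{Conclusion} Take $\varphi=0$, and let $u$ be the resulting solution and $u_0=u(0)$. Then $u_0-u_2(0)\in\cF$, so $u_0\in C_c^\infty(\R^n)$. We have $u_0>0$ for $|x|\le R$ by \eqref{final}. For $|x|\ge R>2T^{1/4}$ we have $u_0=u_2(0)\ge0$. The maximum principle gives $u>0$ for $t>0$.

For fixed $T$, the norm $\|\cdot\|_{K'}$ is equivalent to the supremum norm. So $\pi(\varphi)=u^\varphi(0)-u_0-\varphi\in\cF$ is Lipschitz and vanishes at $0$.

It remains to derive \eqref{speed} from \eqref{profile}. For each $\rho_1>0$, the solution is bounded on $\{\rho\ge\rho_1\}$. On $\{\rho\le\rho_1\}$ it equals $(1+O(\rho_1^\eta))Q_\la$, and $\max_rQ_\la=Q(0)\la^{-\beta}$. By \eqref{size}, the minimum of $\la(s,\cdot)$ on $\{|z|\le R\}$ tends to $0$ as $s\to0$, and so do the points where it is attained. Letting $t\to T$ and then $\rho_1\to0$ gives \eqref{speed}. The same bounds show that the origin is the only blow up point. \qed

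\subsection{Proof of Corollary \ref{rates}}
We take $m=n-d$. If $q=\ell$, we use $f=s^\ell+|z|^{2\ell}$ and $k=2$.

If $q>\ell$, we write $q-\ell=j/k$ with $j,k$ positive even integers, and use \eqref{example}. This is a polynomial because $\ell>\alpha/2>1$, and it satisfies \eqref{H1}. With $\zeta=|z|^k$,
$$f=(s+\zeta)^{\ell-2}\big[(s-\zeta)^2+\zeta^{2+q-\ell}\big].$$
Let $0<\tau<1$. If $|\zeta-s|\ge\tau s$, then $f\ge c_\tau(s+\zeta)^\ell$. If $|\zeta-s|\le\tau s$, then
$$f\ge(2-\tau)^{\ell-2}(1-\tau)^{2+q-\ell}s^q.$$
This proves \eqref{H2}. Since $f=2^{\ell-2}s^q$ at $\zeta=s$, it also proves that $\min_zf=(2^{\ell-2}+o(1))s^q$ as $s\to0$.

In both cases, multiplying $f$ by a positive constant adjusts $A$, and \eqref{speed} gives the claim. Finally, if $q\ge\lceil\frac\alpha2+\frac\alpha g\rceil$, then $\ell=\lfloor q\rfloor$ satisfies $\frac g\alpha(\ell-\frac\alpha2)\ge1$, so \eqref{gap} holds. \qed

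\appendix

\section{A supersolution near the soliton}

\begin{lemma}\label{theta}
Let $0<\ep<N-2$. There are $R_1>0$ and a smooth positive radial function $\Theta$ on $\R^d$ such that $\Theta=r^{-\gamma-\ep}$ for $r\ge R_1$ and
$$-(\Delta_y+pQ^{p-1})\Theta\gtrsim(1+r)^{-2}\Theta.$$
\end{lemma}

\begin{proof}
The positive function $\Psi=\Lambda Q$ solves $(\Delta_y+pQ^{p-1})\Psi=0$. Hence, for radial $\phi$,
\begin{equation}\label{flux}
-(\Delta_y+pQ^{p-1})(\Psi\phi)=\frac{I'}{r^{d-1}\Psi},\qquad I=-r^{d-1}\Psi^2\phi'.
\end{equation}
Let $I_\infty$ correspond to $\phi_\infty=r^{-\gamma-\ep}/\Psi$. Since $Q<\Phi$,
\begin{equation}\label{power}
-(\Delta_y+pQ^{p-1})r^{-\gamma-\ep}\ge\ep(N-2-\ep)\,r^{-\gamma-\ep-2},
\end{equation}
so $I_\infty'>0$. By \eqref{Qasy}, $\phi_\infty\to0$ and $I_\infty=(\alpha\ep+o(1))r^{N-2-\ep}$ as $r\to\infty$.

Pick $R_1$ with $I_\infty(R_1)>0$. Pick a smooth function $I$ with $I'>0$ on $(0,\infty)$, $I=r^d$ near $0$, and $I=I_\infty$ on $[R_1,\infty)$. Set
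$$\Theta(r)=\Psi(r)\int_r^\infty\frac{I(\tau)}{\tau^{d-1}\Psi(\tau)^2}\,d\tau.$$
This function is smooth and positive on $\R^d$, and equals $r^{-\gamma-\ep}$ for $r\ge R_1$. The inequality follows from \eqref{power} for $r\ge R_1$. For $r\le R_1$ it follows from \eqref{flux}, whose right hand side is continuous and positive on $[0,R_1]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Co} C. Collot, Nonradial type II blow up for the energy-supercritical semilinear heat equation, Anal. PDE 10 (2017).

\bibitem{CGM} C. Collot, T.-E. Ghoul, N. Masmoudi, Singularity formation for Burgers' equation with transverse viscosity, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{CMR} C. Collot, F. Merle, P. Rapha\"el, On strongly anisotropic type II blow up, arXiv:1709.04941. Published as: Strongly anisotropic type II blow up at an isolated point, J. Amer. Math. Soc. 33 (2020). We refer to the arXiv version.

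\bibitem{DMW} M. del Pino, M. Musso, J. Wei, Geometry driven type II higher dimensional blow-up for the critical heat equation, J. Funct. Anal. 280 (2021).

\bibitem{DMWZ} M. del Pino, M. Musso, J. Wei, Y. Zhou, Collapsing-tube type II blow-up for the energy-supercritical heat equation, arXiv:2607.16733.

\bibitem{GNW} C. Gui, W.-M. Ni, X. Wang, On the stability and instability of positive steady states of a semilinear heat equation in $\R^n$, Comm. Pure Appl. Math. 45 (1992).

\bibitem{Han} Q. Han, On the Schauder estimates of solutions to parabolic equations, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 27 (1998).

\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, C. R. Acad. Sci. Paris S\'er. I 319 (1994).

\bibitem{XL} X. Li, Slow blowup solutions for the focusing energy supercritical nonlinear Schr\"odinger equation, arXiv:2610.34448.

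\bibitem{Li} Y. Li, Asymptotic behavior of positive solutions of equation $\Delta u+K(x)u^p=0$ in $\R^n$, J. Differential Equations 95 (1992).

\bibitem{Ma} H. Matano, Blow-up in nonlinear heat equations with supercritical power nonlinearity, Contemp. Math. 446 (2007).

\bibitem{Mi1} N. Mizoguchi, Type-II blowup for a semilinear heat equation, Adv. Differential Equations 9 (2004).

\bibitem{Mi2} N. Mizoguchi, Blow-up rate of type II and the braid group theory, Trans. Amer. Math. Soc. 363 (2011).

\bibitem{MS} A. Mukai, Y. Seki, Refined construction of type II blow-up solutions for semilinear heat equations with Joseph--Lundgren supercritical nonlinearity, Discrete Contin. Dyn. Syst. 41 (2021).

\bibitem{QS} P. Quittner, P. Souplet, Oscillatory blow-up and gradient estimates for semilinear heat equations, arXiv:2608.14257.

\bibitem{Se} Y. Seki, Type II blow-up mechanisms in a semilinear heat equation with critical Joseph--Lundgren exponent, J. Funct. Anal. 275 (2018).

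\bibitem{Sz} G. Sz\'ekelyhidi, Minimal hypersurfaces with cylindrical tangent cones, arXiv:2107.14786.

\end{thebibliography}

\end{document}
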